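\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\Fan}{\mathrm{Fan}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bi}{\mathbf i}
\newcommand{\bw}{\mathbf w}
\newcommand{\bs}{\boldsymbol\sigma}
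\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\cp}{\mathord{\cap}}
\newcommand{\cu}{\mathord{\cup}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sort}{sort}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\pr}{pr}

\title{Groves and Symplectic Invariants in Every Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A superposition of $n$ groves in a circular planar electrical network determines an $\Sp(2n)$-invariant tensor. For $n\le 2$, Kogan found a basis of the invariants in which all these tensors have nonnegative integer coefficients. We construct such a basis for every $n$. It is indexed by $(n+1)$-noncrossing matchings and is compatible with rotation.

The construction handles all boundary partitions at once. It gives the electrical canonical basis of the grove algebra conjectured by Gao, Lam, and Xu, previously known in degrees one and two. We show that rotation acts on this basis by promotion, which proves the cyclic sieving conjecture for staircase plane partitions of every height.
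\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a \emph{network}: a finite graph drawn in a disk, with positive conductances $c_e$ on its edges and with $N$ \emph{nodes} on the boundary circle. A \emph{grove} is a spanning forest each of whose trees meets the nodes. Its trees cut the nodes into the blocks of a noncrossing partition $\sigma$, and we write $Z[\sigma]$ for the total weight of the groves with partition $\sigma$. The partition into singletons gives $Z_{\mathrm{unc}}$. By work of Kenyon and Wilson \cite{KW}, each ratio $Z[\sigma]/Z_{\mathrm{unc}}$ is a polynomial in the response matrix $L$ of $G$.

Kogan \cite{Kog} connected these partition functions with symplectic invariant theory. Take $N=2m$, and let $\omega$ be the symplectic form on $W=\C^{2n}$. His network tensor is
\[
Z_G(v_1,\dots,v_{2m})=\Pf\bigl(-L_{ij}\,\omega(v_i,v_j)\bigr).
\]
It is a weighted sum of invariant \emph{coloring tensors} $T_H$, one for each superposition $H$ of $n$ groves. For $n=1$ the nonzero $T_H$ are Temperley--Lieb tensors. For $n=2$, his main theorem expands $Z_G$ with nonnegative coefficients in a basis indexed by $3$-noncrossing matchings. The proof uses local reduction rules that are particular to two layers.

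We remove the restriction on $n$. A perfect matching is \emph{$(n+1)$-noncrossing} if no $n+1$ of its chords cross one another.

\begin{thm}\label{thm:sp}
For all $n,m\ge1$, the space $\Hom_{\Sp(2n)}(W^{\otimes 2m},\C)$ has a basis $\{\cT_\xi\}$, indexed by the $(n+1)$-noncrossing matchings of the nodes, with the following properties.
\begin{enumerate}
\item For every superposition $H$ of $n$ groves in a network $G$ with $2m$ nodes, $T_H=\sum_\xi a_\xi(H)\cT_\xi$ with nonnegative integers $a_\xi(H)$. Hence
\[
Z_G=\frac1{Z_{\mathrm{unc}}^n}\sum_\xi Z[\xi]\,\cT_\xi,
\qquad Z[\xi]=\sum_H w(H)\,a_\xi(H),
\]
where $w(H)$ is the product of the conductances of $H$, with multiplicity.
\item The $\cT_\xi$ generate the same abelian group as these coloring tensors.
\item If $\xi'$ is obtained from $\xi$ by the rotation $i\mapsto i-1$, then
\[
\cT_{\xi'}(v_1,\dots,v_{2m})=-\cT_\xi(v_{2m},v_1,\dots,v_{2m-1}).
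\]
\end{enumerate}
\end{thm}

The tensor $Z_G$ only sees partitions with blocks of size at most two, and Kogan asks for a construction that includes all partitions. We deduce Theorem~\ref{thm:sp} from such a construction. The \emph{grove algebra} of Gao, Lam, and Xu \cite{GLX} is the ring generated by the $Z[\sigma]$, subject to the homogeneous relations that hold for all networks with $N$ nodes. An \emph{$n$-fan} is a nested $n$-tuple of Dyck paths of length $2N$.

\begin{thm}\label{thm:grove}
The grove algebra has a basis $\{E_{\bP}\}$, whose elements of degree $n$ are indexed by $n$-fans, with the following properties.
\begin{enumerate}
\item The elements of degree one are the $Z[\sigma]$.
\item On every network, $E_{\bP}$ is a polynomial in the conductances with nonnegative integer coefficients.
\item Every product $E_{\bP}E_{\bQ}$ is a nonnegative integer combination of basis elements.
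\item The $\Z/2N\Z$ rotation of medial graphs permutes the basis, acting on the indices by promotion.
\item Let $\cX_\tau$ be an electroid variety, by which we mean the Zariski closure of a cell in Lam's compactified space of networks \cite{Lam}. The $E_{\bP}$ that do not vanish on $\cX_\tau$ form a basis of its homogeneous coordinate ring, and they are strictly positive on the cell.
\end{enumerate}
\end{thm}

This proves Conjectures 1.4 and 1.5 of \cite{GLX}. Parts (2) and (3) are stronger than conjectured there, where only nonnegative values and positive expansions of monomials in the $Z[\sigma]$ are required. Gao, Lam, and Xu constructed a basis in degree two, the bush basis. Hopkins, Kim, and Pfannerer \cite{HKP} used it to prove the height two case of a cyclic sieving conjecture for staircase plane partitions, and showed that a suitable basis in all degrees would give all heights. We therefore obtain that conjecture as well (Corollary~\ref{cor:csp}). The corresponding results for the Grassmannian are due to Rhoades \cite{Rho} and Lam \cite{Lam2}.

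Our basis vectors are classes of indecomposable objects in a category, and we do not give graphical reduction rules for them. For $n=1$ the $\cT_\xi$ are the Temperley--Lieb tensors. For $n=2$, Kogan's basis tensors are nonnegative integer combinations of ours, but we do not claim that the two bases coincide.

The category is a cyclotomic quotient of the affine VW supercategory \cite{VW}, which comes from the periplectic Lie superalgebra. Serganova observed (see \cite{NS}) that periplectic translation functors satisfy the relations of the electrical Lie algebra of Lam and Pylyavskyy \cite{LP}. Coulembier and Ehrig \cite{CE} determined the quotient of level one. Nehme and Stroppel \cite{NS} categorified higher level Fock spaces using quotients with generic parameters. Our Lemmas~\ref{lem:basis} and~\ref{lem:split} are close to their results; we give proofs because we need all the parameters to be equal. Passing between equal and generic parameters is a method familiar from Ariki's work on Hecke algebras \cite{Ari}, and Lemma~\ref{lem:split} is analogous to the categorical comultiplication of \cite{BSW}.

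Section~\ref{sec:networks} encodes superpositions as vectors in a tensor power of a Temperley--Lieb module. Section~\ref{sec:category} constructs a cone of such vectors from the category. Section~\ref{sec:basis} shows that planar operations preserve the cone and proves Theorem~\ref{thm:grove}. Section~\ref{sec:sp} proves Theorem~\ref{thm:sp}.

\section{Electrical networks and superpositions of groves}\label{sec:networks}

We write $\N=\{0,1,2,\dots\}$. Each component of a network is assumed to contain a node. Mark $2N$ points on the circle, with node $i$ between points $2i-1$ and $2i$. Let $\NC_N$ be the set of noncrossing matchings of these points. We identify a matching with the partition that groups together the nodes in each of its regions. For a set $I$ of points and any perfect matching $\sigma$, let $h_I(\sigma)$ count the arcs with exactly one end in $I$. The heights $h_k=h_{[1,k]}$ identify $\NC_N$ with the set of Dyck paths. The lowest path is the \emph{zigzag} $12|34|\cdots$, and the highest is the \emph{rainbow} of $N$ nested arcs.

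Let $U_N$ be the complex vector space with basis $\NC_N$, and put $\Psi_G=\sum_\sigma Z[\sigma]\,\sigma$. A superposition $H$ assigns to each edge a multiplicity $\mu_H(e)\in\{0,\dots,n\}$. We have
\begin{equation}\label{eq:psi}
\Psi_G^{\otimes n}=\sum_H w(H)\Psi_H,\qquad
\Psi_H=\sum_{(F_1,\dots,F_n)}\sigma(F_1)\otimes\dots\otimes\sigma(F_n),
\end{equation}
where the last sum runs over tuples of groves that use each edge $e$ exactly $\mu_H(e)$ times, and $\sigma(F)$ is the partition of $F$. Let $V_{n,N}\subset U_N^{\otimes n}$ be the span of all the $\Psi_G^{\otimes n}$, or equivalently of all the $\Psi_H$. By definition, the degree $n$ part of the grove algebra is the dual space of $V_{n,N}$.

We identify a tuple $\bs=(\sigma_1,\dots,\sigma_n)$ with the corresponding pure tensor. It \emph{occurs} in a vector if its coefficient there is nonzero.

\subsection{Coloring tensors}

Let $N=2m$, and let $e_1,\dots,e_n,f_1,\dots,f_n$ be a symplectic basis of $W$. A basis tensor $v$ of $W^{\otimes 2m}$ is specified by the sets $R_\ell$ and $S_\ell$ of positions carrying $e_\ell$ and $f_\ell$. Suppose that, for each $\ell$, the nonsingleton blocks of $\sigma_\ell$ are pairs that match $R_\ell$ bijectively with $S_\ell$. Ordering both sets increasingly turns this bijection into a permutation $\beta_\ell$. Let $\beta$ be the permutation listing $R_1,S_1,\dots,R_n,S_n$, each increasingly, and put
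\[
\Pi(\bs)(v)=\sgn(\beta)\prod_{\ell=1}^n(-1)^{\binom{|R_\ell|}2}\sgn(\beta_\ell).
\]
In all other cases put $\Pi(\bs)(v)=0$. This defines a linear map $\Pi$ from $U_{2m}^{\otimes n}$ to $\Hom(W^{\otimes 2m},\C)$. The coloring tensor of \cite[Definition 2.4]{Kog} is $T_H=\Pi(\Psi_H)$.

\begin{lem}[Kogan]\label{lem:kogan}
We have $\Pi(\Psi_G^{\otimes n})=Z_{\mathrm{unc}}^nZ_G$, and $\Pi$ maps $V_{n,2m}$ onto $\Hom_{\Sp(2n)}(W^{\otimes 2m},\C)$.
\end{lem}

\begin{proof}
The identity is established for every $n$ in the proof of \cite[Lemma 2.6]{Kog}. For the second claim we follow \cite[Corollary 4.8]{Kog}. The entries $L_{ij}$ with $i<j$ range over a set with nonempty interior \cite{CIM}. Expanding the Pfaffian therefore shows that the $Z_G$ have the same span as the products $\prod\omega(v_i,v_j)$ over perfect matchings. These span the invariants by the first fundamental theorem.
\end{proof}

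\subsection{Temperley--Lieb operators}

Draw matchings below a horizontal line. Stacking a crossingless tangle on top gives a map $U_N\to U_{N'}$, where a closed loop has value zero. We let such maps act diagonally on tensor powers.

Let $\TL$ be the Temperley--Lieb algebra with loop value zero and strands indexed by $\Z$. Its generator $\theta_i$ has a cap and a cup on strands $i,i+1$, and crossingless diagrams form a basis. The generators $\theta_1,\dots,\theta_{2N-1}$ act on $U_N$. Define $\theta_i^{(k)}\in\TL^{\otimes n}$ by
\[
(1+z\theta_i)^{\otimes n}=\sum_k z^k\theta_i^{(k)}.
\]
Since $\theta_i^2=0$, we have $(\theta_i^{(1)})^k=k!\,\theta_i^{(k)}$.

\begin{lem}\label{lem:medial}
Every $\Psi_H$ is obtained from the basis vector of $U_1^{\otimes n}$ by applying crossingless tangles and operators $\theta_i^{(k)}$, passing only through spaces $U_{N'}^{\otimes n}$ with $N'\ge1$.
\end{lem}

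\begin{proof}
Subsets of the edges of $G$ correspond to resolutions of all crossings of the medial graph. A closed loop appears exactly when the subset has a cycle or a component without a node. So groves correspond to loopless resolutions. Draw the medial graph below the line and read it from bottom to top. It starts with a single arc, and every later level is nonempty because each component reaches the line. Local extrema give crossingless tangles. The crossing of an edge $e$ gives $1+c_e\theta_i$ or $c_e+\theta_i$. Now take the $n$th tensor power and extract the coefficient of $w(H)$.
\end{proof}

In particular, $1+c\,\theta_{2i}$ adds an edge between nodes $i$ and $i+1$, and $c+\theta_{2i-1}$ adds a boundary spike at node $i$.

Let $\cF$ be the vector space with basis the integer partitions. The content $c(x)$ of a box $x$ is its column minus its row. Coulembier and Ehrig \cite[Section 4]{CE} construct an action of $\TL$ on $\cF$ with this property:
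\begin{itemize}
\item[(F)] If a box of content $i$ can be added to $\lambda$, then $\theta_i\lambda$ is the resulting partition. Otherwise $\theta_i\lambda$ is zero or a single partition with fewer boxes than $\lambda$.
\end{itemize}

Dyck paths of length $2N$ correspond to partitions between the staircase $(N,\dots,2,1)$ and the $N\times N$ square. The zigzag corresponds to the staircase, and turning a valley at position $i$ into a peak adds a box of content $i-N$. We use this to regard $U_N$ as a subspace of $\cF$.

For $\sigma\in\NC_N$, let $D_\sigma\in\TL$ be the diagram on strands $1-N,\dots,N$ with the rainbow at the bottom and $\sigma$ at the top. Applying $\theta_0$, then $\theta_{-1}\theta_1$, and so on through the antidiagonals of the staircase gives $D_{\mathrm{zigzag}}$. Moreover $\theta_i$ turns a valley at $i$ into a peak. Hence
\begin{equation}\label{eq:D}
D_\sigma\,\varnothing=\sigma .
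\end{equation}
It follows that $\theta_i$ on $U_N$ is the restriction of $\theta_{i-N}$ on $\cF$.

\subsection{Fans}

A \emph{chain} is a tuple of partitions $\bP=(P_1\supseteq\dots\supseteq P_n)$. The chains lying in $U_N^{\otimes n}$ form the set $\Fan_{n,N}$ of $n$-fans. For any $n$-tuple $\bl$ of partitions, let $\pi_{\bl}(x)$ be the number of its members that contain the box $x$. Let $\sort(\bl)$ be the chain with the same function $\pi$. On Dyck paths, this sorts the heights at each position. Let $|x|$ be the row plus the column of $x$, and define the \emph{size}
\[
\|\bl\|=\Bigl(\sum_x\pi_{\bl}(x),\ \sum_x|x|\,\pi_{\bl}(x)\Bigr)\in\Z^2.
\]
Sizes are compared lexicographically. For a chain $\bP$, put
\begin{equation}\label{eq:monomial}
\Psi_{\bP}=\Bigl(\prod_x\theta_{c(x)}^{(\pi_{\bP}(x))}\Bigr)\varnothing^{\otimes n},
\end{equation}
where boxes with smaller $|x|$ act first. These vectors are analogues of the monomial basis of Leclerc and Toffin \cite{LT}.

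\begin{lem}\label{lem:triangular}
The vector $\Psi_{\bP}$ is the sum of the tuples $\bl$ with $\sort(\bl)=\bP$, plus an $\N$-combination of tuples of smaller size. If $\bP\in\Fan_{n,N}$, then $\Psi_{\bP}=\Psi_H$ for a superposition $H$ in a network with $N$ nodes.
\end{lem}

\begin{proof}
A term of \eqref{eq:monomial} is a choice of sets of boxes $J_1,\dots,J_n$ that cover each $x$ exactly $\pi_{\bP}(x)$ times. Suppose the term is a nonzero tuple $\bl$. By (F), $\lambda_a$ has at most $|J_a|$ boxes, with equality only if every step adds a box. In that case $\lambda_a$ and $J_a$ have equally many boxes on each diagonal, and $\lambda_a$ has the initial ones. So $\|\bl\|\le\|\bP\|$, with equality exactly when $J_a=\lambda_a$ for all $a$. Each tuple that sorts to $\bP$ arises once in this way.

If $\bP$ is a fan, the staircase boxes produce the $n$th power of the zigzag, which belongs to the network with no edges. Each remaining factor adds a boundary edge or spike of prescribed multiplicity.
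\end{proof}

Let $V_n\subset\cF^{\otimes n}$ be the span of all the $\Psi_{\bP}$. By the lemma they form a basis of $V_n$, and
\begin{equation}\label{eq:determined}
\text{a vector in $V_n$ is determined by its coefficients at chains.}
\end{equation}

\section{The periplectic category}\label{sec:category}

\subsection{Cyclotomic quotients}

The affine VW supercategory $\cA$ \cite{VW} is a strict monoidal supercategory with objects $r\in\N$. It is generated by an even crossing $s\colon2\to2$, an even dot $y\colon1\to1$, an odd cap $\cp\colon2\to0$, and an odd cup $\cu\colon0\to2$. Subscripts indicate positions, counted from the left. The relations are
\begin{equation}\label{eq:relations}
\begin{gathered}
s^2=1,\qquad s_1s_2s_1=s_2s_1s_2,\qquad \cp_1\cu_2=-1,\qquad \cp_2\cu_1=1,\\
s_2\cu_1=s_1\cu_2,\qquad s\cu=-\cu,\\
y_2=sy_1s+s+\cu\cp,\qquad \cp y_2=\cp(y_1+1).
\end{gathered}
\end{equation}
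They are unchanged if a scalar is added to $y$. They imply $\cp_1s_2=\cp_2s_1$, $\cp s=\cp$, $y_2\cu=(y_1-1)\cu$, and
\begin{equation}\label{eq:slide}
y_2s-sy_1=1+\cu\cp,\qquad sy_2-y_1s=1-\cu\cp .
\end{equation}

We use the basis theorem \cite[Theorem 2]{VW} in the following form. For each perfect matching of $r+r'$ endpoints, choose a diagram without closed strands, and choose a point on each strand. Placing any numbers of dots at these points gives a basis of $\cA(r,r')$. Changing the choices alters these elements only by signs and by terms with fewer dots.

For every polynomial $p$,
\begin{equation}\label{eq:bubble}
s\,p(y_1)\cu=-p(y_1)\cu,\qquad \cp\,p(y_1)\cu=0 .
\end{equation}
Indeed, suppose $v=y_1^j\cu$ satisfies $sv=-v$. Then $\cp v=\cp sv=-\cp v$, so $\cp v=0$. By \eqref{eq:slide}, $sy_1v=-y_2v-v=-y_1v$, and \eqref{eq:bubble} follows by induction.

Extend scalars to a commutative $\C$-algebra $R$, and let $f\in R[y]$ be monic. Let $\cA_f$ be the quotient of $\cA$ by the ideal generated by the endomorphisms $f(y_1)$ of all objects $r\ge1$.

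\begin{lem}\label{lem:basis}
If $r+r'=2k$, then $\cA_f(r,r')$ is a free $R$-module of rank $(\deg f)^k(2k-1)!!$.
\end{lem}

\begin{proof}
Bending strands around the right side preserves the ideal, so we may take $r=0$. For each matching $\eta$ of $2k$ points, fix a permutation $w_\eta$ that takes $12|34|\cdots$ to $\eta$. The basis theorem identifies $\cA(0,2k)$ with $\bigoplus_\eta R[y]^{\otimes k}$ through the elements
\[
w_\eta\bigl(p_1(y_1)\cu\otimes\dots\otimes p_k(y_1)\cu\bigr).
\]
Let $I'$ be the span of those in which $f$ divides some $p_j$. It suffices to show that $I'$ equals the part $I$ of the ideal in $\cA(0,2k)$.

By the snake relations, every morphism $0\to1+j$ has the form $(1\otimes\psi)\cu$. Hence $I=\cA(2,2k)v$, where $v=f(y_1)\cu$. The interchange law gives $I'\subseteq I$. Conversely, by the basis theorem $\cA(2,2k)$ is spanned by morphisms $\psi\,\cp\,y_1^j$ and
\[
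w_\eta\bigl(p_1(y_1)\cu\otimes\dots\otimes s^\epsilon p(y_1,y_2)\otimes\dots\otimes p_k(y_1)\cu\bigr),\qquad\epsilon\in\{0,1\}.
\]
By \eqref{eq:bubble}, those of the first kind kill $v$ and those of the second kind send $v$ into $I'$.
\end{proof}

Let $\cC_f$ be the category obtained from $\cA_f$ by forgetting parity and adjoining direct sums and summands. Suppose $R$ is a field. Consider a summand on which $(y_k,y_{k+1})$ has generalized eigenvalues $(\alpha,\alpha')$ with $\alpha-\alpha'\notin\Z$. The cap $\cp_k$ vanishes there. Put $\varphi_k=s_k(y_k-y_{k+1})+1$. On this summand, \eqref{eq:slide} gives
\begin{equation}\label{eq:intertwiner}
y_k\varphi_k=\varphi_ky_{k+1},\qquad y_{k+1}\varphi_k=\varphi_ky_k,\qquad
\varphi_k^2=1-(y_k-y_{k+1})^2 .
\end{equation}
So $\varphi_k$ is an isomorphism that exchanges the two dots. By induction on $k$, every eigenvalue of a dot differs from a root of $f$ by an integer.

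Write $\cC_n$ for $\cC_f$ with $R=\C$ and $f=y^n$, and write $\one$ for the object $0\in\N$. This is a Krull--Schmidt category. Let $K_n$ be its complexified split Grothendieck group. Let $\Theta_iX$ be the generalized $i$-eigenspace of the last dot on $X\otimes1$. For a word $\bi=i_1\cdots i_r$ in the integers, put
\[
\Theta_{\bi}=\Theta_{i_r}\cdots\Theta_{i_1},\qquad
\theta_{\bi}=\theta_{i_r}^{(1)}\cdots\theta_{i_1}^{(1)}\in\TL^{\otimes n}.
\]
The category $\cC_1$ is the periplectic Deligne category, and its dots are the Jucys--Murphy elements.

\begin{thm}[{Coulembier--Ehrig \cite[Sections 2--4]{CE}}]\label{thm:CE}
The indecomposable objects of $\cC_1$ are indexed by partitions, with $\one$ indexed by $\varnothing$. Under the resulting identification $K_1=\cF$, the functor $\Theta_i$ acts as $\theta_i$.
\end{thm}

The sign conventions of \cite{CE} and \cite{VW} differ by $i\mapsto-i$. This only transposes the partitions.

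\subsection{Simple modules}

A \emph{module} is a linear functor $M$ from $\cA$ to finite-dimensional complex vector spaces on which all dots have integer eigenvalues. Let $M(\bi)\subseteq M(r)$ be the joint generalized eigenspace of the dots with eigenvalues $\bi$. We extend $\dim M(\bi)$ and $\theta_{\bi}$ linearly to finite combinations of words.

If $S$ is a simple module and $S(r)\ne0$, then $S(r)$ is a simple $\cA(r,r)$-module that determines $S$. Its multiplicity in $M(r)$ is the composition multiplicity $[M:S]$. The least such $r$ is the \emph{depth} of $S$. The indecomposable objects $Q$ of $\cC_n$ correspond to the simple modules $S_Q$ killed by $y_1^n$, and $\dim S_Q(X)$ is the multiplicity of $Q$ in $X$.

If $S$ has depth $r$, then all caps kill $S(r)$. So $S(r)$ is a simple module for the degenerate affine Hecke algebra $\mathcal H_r$, and this module determines $S$. We need three facts about $\mathcal H_r$ over $\C$ \cite[Chapters 4, 5, and 9]{Kle}.
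\begin{itemize}
\item[(H1)] The formal characters of the simple modules are linearly independent. The words in the character of one simple module are rearrangements of each other.
\item[(H2)] There is a unique simple module on which every dot has the single eigenvalue $i$. Its dimension is $r!$.
\item[(H3)] The number of simple modules of $\mathcal H_r/(y_1^n)$ is the dimension of the degree $r$ part of the irreducible $\mathfrak{sl}_\infty$-module of highest weight $n\Lambda_0$. By the semistandard tableau basis, this is the number of chains $P_1\supseteq\dots\supseteq P_n$ with $r$ boxes in total.
\end{itemize}

\begin{lem}\label{lem:words}
For each simple module $S$ there is a finite rational combination $u$ of words such that $\dim M(u)=[M:S]$ for every module $M$. In particular, the classes $[\Theta_{\bi}\one]$ span $K_n$.
\end{lem}

\begin{proof}
First, only finitely many simple modules are nonzero on a given word $\bi$ of length $r$. Let $S_1,\dots,S_k$ be distinct ones. By the density theorem, $\prod_j\operatorname{End}S_j(\bi)$ is a quotient of $\cA(r,r)$ as a bimodule over $\C[y_1,\dots,y_r]$. It therefore has $(2r-1)!!$ generators. Its $k$ factors are supported at the same maximal ideal, so $k\le(2r-1)!!$.

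It suffices to find $u$ with $\dim S'(u)=\delta_{SS'}$ for all simple $S'$. We induct on the depth $r$ of $S$. By (H1), some combination $u_0$ of the rearrangements of one word of length $r$ works for all $S'$ of depth at least $r$. Only finitely many $S'$ of smaller depth have $\dim S'(u_0)\ne0$. Subtract from $u_0$ the corresponding multiples of their combinations.

For $S=S_Q$, the combination $u$ of the classes $[\Theta_{\bi}\one]$ equals $[Q]$.
\end{proof}

\subsection{Separating the layers}

Fix $n',n''\ge1$ and let $f=y^{n'}(y-t)^{n''}$. For a set $J$ of positions, $\bi_J$ denotes the corresponding subword of $\bi$.

\begin{lem}\label{lem:split}
Over $\C((t))$, the complexified split Grothendieck group of $\cC_f$ is $K_{n'}\otimes K_{n''}$. Indecomposable objects correspond to pairs of indecomposable objects. The summand on which $y_k$ has generalized eigenvalue $i_k$ for $k\in J$, and $t+i_k$ for $k\notin J$, has class $[\Theta_{\bi_J}\one]\otimes[\Theta_{\bi_{J^c}}\one]$.
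\end{lem}

\begin{proof}
Give a strand type $\circ$ or $\bullet$ according as its eigenvalue lies in $\Z$ or $t+\Z$. In any one computation, the projection onto a type is a fixed polynomial in the dot on that strand. Cups and caps only join strands of equal type.

If position $i$ of the target and position $j$ of the source have different types, then the operator $\psi\mapsto y_i\psi-\psi y_j$ is invertible on morphisms, and its inverse is a polynomial in it. Applying this to \eqref{eq:slide} gives three facts about the components of a crossing.
\begin{enumerate}
\item[(i)] The components between a pair of equal types and a pair of unequal types vanish.
\item[(ii)] The components ${\circ\bullet}\to{\circ\bullet}$ and ${\bullet\circ}\to{\bullet\circ}$ are polynomials in the dots.
\item[(iii)] The components between ${\circ\circ}$ and ${\bullet\bullet}$ are sums of terms $p(y_1)\cu\cp\,q(y_1)$.
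\end{enumerate}

Project all endpoints of each generator onto type $\circ$. The projected generators again satisfy \eqref{eq:relations}. To see this, project a relation and expand it over the types of the intermediate strands. By (i), terms with an intermediate $\bullet$ arise only from $s^2$, $sy_1s$, $s\cu$, and the two sides of the braid relation. By (ii) and (iii), each such term contains a dotted circle, so it vanishes by \eqref{eq:bubble}. The same holds for type $\bullet$, with dot $y-t$.

Now place the $\circ$ strands to the left of the $\bullet$ strands. By \eqref{eq:intertwiner}, the first $\bullet$ strand can be moved to position one, so $(y-t)^{n''}$ vanishes on it. We obtain a functor $\Phi$ to $\cC_f$ from the super tensor product of $\cA_{y^{n'}}$ and $\cA_{y^{n''}}$.

We show that $\Phi$ is full by induction on the number of crossings in a dotted diagram between two such sequences of types. Modulo diagrams with fewer crossings, a polynomial in a dot slides along its strand, with an integer shift at each cup or cap. So we may apply planar isotopies and Reidemeister moves that do not add crossings, up to sign and such diagrams. By the usual removal of loops and lenses, these moves take any diagram to any chosen minimal diagram of its matching, possibly with disjoint circles. A circle gives zero. If a strand joins different types, sliding the projection from one end to the other gives zero. Otherwise we choose the minimal diagram to be a $\circ$ diagram next to a $\bullet$ diagram. Sliding copies of the projections onto all its segments gives an element of the image of $\Phi$.

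By \eqref{eq:intertwiner}, every sequence of types is isomorphic to the sorted one. Summing over all sequences of types, fullness gives a surjection onto $\cA_f(r,r')$. Its source has one basis element for each matching together with one of $n'+n''$ choices on each strand. By Lemma~\ref{lem:basis} the dimensions agree, so $\Phi$ is faithful. It becomes an equivalence once sums and summands are adjoined.

The indecomposable objects of $\cC_{n'}$ and $\cC_{n''}$ have purely even local endomorphism rings with residue field $\C$. Their products are therefore indecomposable and pairwise nonisomorphic, also after extending scalars. The last assertion follows from \eqref{eq:intertwiner}.
\end{proof}

\begin{prop}\label{prop:cone}
There is an isomorphism $\phi_n\colon K_n\to V_n$ with $\phi_n[\one]=\varnothing^{\otimes n}$ and $\phi_n\Theta_i=\theta_i^{(1)}\phi_n$. Let $C_n$ be the set of images of objects, so that $C_n$ is the $\N$-span of a basis of $V_n$. Then:
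\begin{enumerate}
\item Vectors in $C_n$ have nonnegative integer coefficients at all tuples.
\item Every vector in $C_{n'+n''}$ is a sum of vectors $v'\otimes v''$ with $v'\in C_{n'}$ and $v''\in C_{n''}$.
\item Each $\theta_i^{(k)}$ preserves $C_n$. In particular, all $\Psi_{\bP}$ lie in $C_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider $\cC_f$ over $\C[[t]]$. Its morphism spaces are free of finite rank, so idempotents and isomorphisms lift from $t=0$. Thus every object of $\cC_{n'+n''}$ has a lift, unique up to isomorphism. Invert $t$ and apply Lemma~\ref{lem:split}. This gives a linear map
\[
\Delta\colon K_{n'+n''}\to K_{n'}\otimes K_{n''}
\]
that sends the class of an object to a sum of products of classes of objects. The projection onto $\Theta_{\bi}\one$ lifts within the commutative algebra generated by the dots. The lift selects the eigenvalues congruent to $\bi$ modulo $t$. Hence
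\[
\Delta[\Theta_{\bi}\one]=\sum_J[\Theta_{\bi_J}\one]\otimes[\Theta_{\bi_{J^c}}\one].
\]

Iterating $\Delta$ and using Theorem~\ref{thm:CE} gives a map $\phi_n\colon K_n\to\cF^{\otimes n}$ that satisfies (1), with $\phi_n[\Theta_{\bi}\one]=\theta_{\bi}\varnothing^{\otimes n}$. These classes span $K_n$. Therefore $\phi_n\Theta_i=\theta_i^{(1)}\phi_n$ and $\phi_{n'+n''}=(\phi_{n'}\otimes\phi_{n''})\Delta$, which gives (2).

Let $K_n^{\le r}$ be spanned by the $[Q]$ for which $S_Q$ has depth at most $r$. By (H3), its dimension is at most the number of chains with at most $r$ boxes. Its image contains the independent vectors $\Psi_{\bP}$ for all these chains. So $\phi_n$ maps $K_n^{\le r}$ isomorphically onto their span, and $\phi_n$ is an isomorphism onto $V_n$.

Finally, caps between the last $k$ strands vanish on $\Theta_i^kX$. By \eqref{eq:slide}, $S_Q(\Theta_i^kX)$ is then an $\mathcal H_k$-module on which every dot has the single eigenvalue $i$. By (H2), its dimension is divisible by $k!$. So every multiplicity in $\Theta_i^kX$ is divisible by $k!$, which proves (3).
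\end{proof}

\section{The electrical canonical basis}\label{sec:basis}

When a vector is an $\N$-combination of a given basis, we call the basis vectors that appear its \emph{constituents}. All our bases have nonnegative coefficients. So a tuple that occurs in a constituent also occurs in the vector.

Let $V'_{n,N}$ be the span of the $\Psi_{\bP}$ with $\bP\in\Fan_{n,N}$. By \eqref{eq:determined}, it equals $V_n\cap U_N^{\otimes n}$. It contains the constituents of these $\Psi_{\bP}$, so they form a basis of it. Their $\N$-span is
\[
C_{n,N}:=C_n\cap U_N^{\otimes n}.
\]

\subsection{Changing the number of nodes}

To compare different values of $N$, we let the vectors of $C_{n,N}$ act as operators. Extend $\sigma\mapsto D_\sigma$ to a linear map $v\mapsto D_v$ from $U_N^{\otimes n}$ to $\TL^{\otimes n}$.

\begin{lem}\label{lem:transport}
If $v\in C_{n,N}$, then every horizontal translate of $D_v$ preserves $C_n$.
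\end{lem}

\begin{proof}
We may assume that $v=\phi_n[Q]$ is a constituent of $\Psi_{\bP}$ for a fan $\bP$. Let $\bw$ be the word obtained from \eqref{eq:monomial} by replacing each $\theta_i^{(k)}$ with $k$ letters $i$. Then $S_Q(\bw)\ne0$, and $\theta_{\bw}$ is a positive multiple of $D_{\Psi_{\bP}}$. Let $u$ be the combination given by Lemma~\ref{lem:words} for $S_Q$. Then $\theta_u\varnothing^{\otimes n}=v$, and every module $M$ satisfies
\begin{equation}\label{eq:sandwich}
\dim M(u)\in\N,\qquad \dim M(\bw)-\dim M(u)\in\N .
\end{equation}

Fix $j\in\Z$, an object $X$ of $\cC_n$, and an indecomposable object $Q'$. Define a module by $M(r)=S_{Q'}(X\otimes r)$, with $y$ acting as $y-j$. Write $\bi+j$ for the word with $j$ added to every letter. Then $\dim M(\bi)$ is the multiplicity of $Q'$ in $\Theta_{\bi+j}X$. By \eqref{eq:sandwich}, both $\theta_{u+j}$ and $\theta_{\bw+j}-\theta_{u+j}$ preserve $C_n$. It remains to show that $\theta_u=D_v$.

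Choose $j$ and $N'$ so that all letters of $u+j$ and $\bw+j$ lie in $[1,N'-1]$. Apply the two operators to the $n$th power of the rainbow in $U_{N'}$, which lies in $C_n$. These letters act only on the right half of the rainbow, where distinct diagrams produce distinct matchings and no loops. Proposition~\ref{prop:cone}(1) therefore gives $0\le\theta_u\le\theta_{\bw}$ coefficientwise in the diagram basis of $\TL^{\otimes n}$. It follows that $\theta_u=D_{v'}$ for some $v'\in U_N^{\otimes n}$. By \eqref{eq:D}, $v'=\theta_u\varnothing^{\otimes n}=v$.
\end{proof}

Define $\iota,\kappa\colon U_N\to U_{N+1}$ as follows: $\iota$ appends an arc on the right, and $\kappa$ encloses the matching in a new outer arc. Both act diagonally on tensor powers.

\begin{cor}\label{cor:embed}
The maps $\iota$ and $\kappa$ send $C_{n,N}$ into $C_{n,N+1}$.
\end{cor}

\begin{proof}
Work with $2N+2$ points. Placing $D_\sigma$ on points $1,\dots,2N$ of the rainbow gives $\iota\sigma$. Placing it on points $2,\dots,2N+1$ of $\iota(\text{rainbow})$ gives $\kappa\sigma$. No loop is closed in either case, because the two families of nested arcs have different centers. Now apply Lemma~\ref{lem:transport}.
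\end{proof}

Consequently the sets
\[
C^{(k)}=\{v\in U_N^{\otimes n}:\iota^kv\in C_{n,N+k}\}
\]
increase with $k$. Each is the $\N$-span of a basis of $V'_{n,N}$. Indeed, the vectors of $V'_{n,N+k}$ in the image of $\iota^k$ form a space of dimension at most $|\Fan_{n,N}|$, by \eqref{eq:determined}. By the corollary, this space is $\iota^kV'_{n,N}$. The constituents of the vectors in $\iota^kC^{(k)}$ lie in it and span it.

The transition matrix from the basis for $C^{(k)}$ to the basis for $C^{(k+1)}$ is invertible and has entries in $\N$. So the sum of all coefficients of all basis vectors decreases strictly, unless the two bases are equal. Hence $C^{(k)}$ is eventually constant.

\begin{defn}
The \emph{canonical basis} $B_{n,N}$ is the basis of $V'_{n,N}$ whose $\N$-span is $C^{(k)}$ for all large $k$.
\end{defn}

Let $\rho$ be the rotation that relabels point $i$ as $i-1$, modulo $2N$.

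\begin{prop}\label{prop:canonical}
The canonical basis has the following properties.
\begin{enumerate}
\item The sets $\N B_{n,N}$, for $N\ge1$, are carried into one another by crossingless tangles and by the operators $\theta_i^{(k)}$.
\item Every $\Psi_H$ lies in $\N B_{n,N}$, and $B_{n,N}$ is a basis of $V_{n,N}$.
\item The rotation $\rho$ permutes $B_{n,N}$.
\item Every element of $B_{n'+n'',N}$ is a sum of vectors $b'\otimes b''$ with $b'\in B_{n',N}$ and $b''\in B_{n'',N}$.
\item The elements of $B_{n,N}$ can be labeled $b_{\bP}$, for $\bP\in\Fan_{n,N}$, so that
\[
\Psi_{\bP}\in b_{\bP}+\sum_{\|\bQ\|<\|\bP\|}\N\,b_{\bQ}.
\]
Every tuple that sorts to $\bP$ occurs in $b_{\bP}$, and all other tuples in $b_{\bP}$ have smaller size.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The operators $\theta_i^{(k)}$ commute with $\iota$, so Proposition~\ref{prop:cone}(3) applies. Let $Y$ be a crossingless tangle from $2N$ to $2N'$ points. Choose large $k,k'$ with $N+k=N'+k'$. To the right of $Y$, place a tangle that takes the zigzag with $k$ arcs to the zigzag with $k'$ arcs without closing a loop. The result is a Temperley--Lieb diagram $Y'$ with $Y'\iota^k=\iota^{k'}Y$. It acts on tensor powers as a product of operators $\theta_i^{(n)}$, so it preserves $C_{n,N+k}$.

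(2) The first claim follows from (1) and Lemma~\ref{lem:medial}. It gives $V_{n,N}\subseteq V'_{n,N}$, and Lemma~\ref{lem:triangular} gives the reverse inclusion.

(3) Let $b\in B_{n,N}$. For large $k$, Corollary~\ref{cor:embed} gives $\kappa\iota^kb\in C_{n,N+k+1}$. Capping the last two points $k$ times produces $\kappa b$. Capping the first two points then produces $\rho b$. By (1), $\rho$ preserves $\N B_{n,N}$. Since $\rho$ has finite order, it is an automorphism of this free commutative monoid, and so it permutes the generators.

(4) Apply Proposition~\ref{prop:cone}(2) to $\iota^kb$ for large $k$. There is no cancellation, so the factors $v'$ and $v''$ involve only matchings in $\iota^k\NC_N$.

(5) The tuple $\bP$ has coefficient one in $\Psi_{\bP}$. It therefore occurs in exactly one constituent $b_{\bP}$, which has multiplicity one. By Lemma~\ref{lem:triangular}, $\bP$ is the unique fan of largest size in $b_{\bP}$. So the $b_{\bP}$ are distinct, and by counting they exhaust the basis. If $b_{\bQ}$ is another constituent of $\Psi_{\bP}$, then $\bQ$ occurs in $\Psi_{\bP}$, so $\|\bQ\|<\|\bP\|$. The last claim now follows from Lemma~\ref{lem:triangular}.
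\end{proof}

\subsection{Rotation and promotion}

Write a fan $\bP$ as its sequence of weakly decreasing height vectors $\mu^0,\dots,\mu^{2N}\in\N^n$. Let $\dom$ take the absolute values of the entries of a vector and sort them decreasingly. The \emph{promotion} $\pr\bP$ has height vectors $\nu^0=\nu^{2N}=0$ and
\begin{equation}\label{eq:local}
\nu^k=\dom(\nu^{k-1}+\mu^{k+1}-\mu^k),\qquad 1\le k<2N .
\end{equation}
This is a permutation of $\Fan_{n,N}$, and it corresponds to piecewise-linear promotion of staircase plane partitions of height $n$ \cite[Section 2]{HKP}.

\begin{prop}\label{prop:promotion}
We have $\rho\,b_{\bP}=b_{\pr\bP}$.
\end{prop}

\begin{proof}
We first find a tuple $\bs$ with $\sort(\bs)=\bP$ and $\sort(\rho\bs)=\pr\bP$. If a single matching has heights $h_k$, then its rotation has heights $h'_k=h_{k+1}-1$ until the arc from point $1$ closes, and $h'_k=h_{k+1}+1$ from then on. Equivalently,
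\begin{equation}\label{eq:single}
h'_0=0,\qquad h'_k=|h'_{k-1}+h_{k+1}-h_k| .
\end{equation}

We build $n$ paths one step at a time. We maintain that the multiset of their pairs $(h_k,h'_{k-1})$ is $\{(\mu^k_a,\nu^{k-1}_a)\}_{a=1}^n$. For $k=1$ all pairs are $(1,0)$. Extend the path with pair $(\mu_a^k,\nu_a^{k-1})$ by the step $\mu_a^{k+1}-\mu_a^k$. By \eqref{eq:local} and \eqref{eq:single}, the new first entries are those of $\mu^{k+1}$ and the new second entries are those of $\nu^k$. The first entries have equal parity, and the two entries of each pair differ by one. So a smaller first entry never has a larger second entry, and the new pairs are the $(\mu_a^{k+1},\nu_a^k)$. This constructs $\bs$.

Now write $\rho b_{\bP}=b_{\chi(\bP)}$. The tuple $\bs$ occurs in $b_{\bP}$, so $\rho\bs$ occurs in $b_{\chi(\bP)}$. Hence either $\pr\bP=\chi(\bP)$ or $\|\pr\bP\|<\|\chi(\bP)\|$. Both $\pr$ and $\chi$ are permutations of $\Fan_{n,N}$, so summing the sizes over all $\bP$ excludes the second case.
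\end{proof}

\begin{cor}\label{cor:csp}
The number of fans in $\Fan_{n,N}$ fixed by $\pr^k$ is the value at $q=\exp(\pi\sqrt{-1}\,k/N)$ of the polynomial
\[
\prod_{1\le i\le j\le N-1}\frac{1-q^{i+j+2n}}{1-q^{i+j}} .
\]
\end{cor}

\begin{proof}
By Proposition~\ref{prop:promotion}, this number is the trace of $\rho^k$ on the degree $n$ part of the grove algebra. The symplectic character computation of \cite[Section 4]{HKP} identifies that trace with the stated value.
\end{proof}

\subsection{Electroid varieties}

We recall the following from \cite{Lam}. The closure in $\mathbb P(U_N)$ of the set of points $[\Psi_G]$ is a union of cells, one for each perfect matching $\tau$ of the $2N$ points. The cell of $\tau$ is parametrized by the positive conductances on a cactus network whose medial graph is a straight chord diagram of $\tau$. The cell of a noncrossing matching $\sigma$ is the point $[\sigma]$. The closure order on cells is the uncrossing order, which is dual to an induced subposet of affine Bruhat order \cite[Sections 4.5--4.6]{Lam}. By the rank criterion for Bruhat order \cite[Theorem 8.3.7]{BB}, this means that
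\[
\tau'\le\tau\quad\Longleftrightarrow\quad h_I(\tau')\le h_I(\tau)\ \text{ for all cyclic intervals $I$}.
\]

The Zariski closure $\cX_\tau$ of the cell is irreducible, by the parametrization. Let $V^n_\tau$ be the span of the vectors $x^{\otimes n}$ with $[x]\in\cX_\tau$. Let $B^n_\tau$ consist of the elements of $B_{n,N}$ that involve only matchings $\sigma\le\tau$.

\begin{lem}\label{lem:tau}
For each $b=b_{\bP}$ there is a perfect matching $\tau_b$ such that $b\in B_\tau^n$ if and only if $\tau_b\le\tau$. Moreover, $h_k(\tau_b)=h_k(P_1)$ for all $k$.
\end{lem}

\begin{proof}
Let $r_I$ be the maximum of $h_I(\sigma)$ over the matchings involved in $b$. The operator $\theta_i$ does not increase $h_k$ for $k\ne i$, and it leaves $h_i=h_{i-1}+1$. By induction over the boxes in \eqref{eq:monomial}, all paths in $\Psi_{\bP}$ lie weakly below $P_1$. Hence $r_{[1,k]}=h_k(P_1)=\mu_1^k$. By Proposition~\ref{prop:promotion}, also $r_{[2,k+1]}=\nu_1^k$.

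For $i\ne j$ define
\[
2a_{ij}=r_{(i,j]}+r_{[i,j)}-r_{(i,j)}-r_{[i,j]} .
\]
Equation \eqref{eq:local} gives $\nu_1^k\ge\nu_1^{k-1}+\mu_1^{k+1}-\mu_1^k$, so $a_{1j}\ge0$. By rotation, all $a_{ij}\ge0$. They are integers because $r_I\equiv|I|\pmod 2$, and $a_{ij}=a_{ji}$ because $r_I=r_{I^c}$. The sum $\sum_{j\ne i}a_{ij}$ telescopes to $1$. So $(a_{ij})$ is the adjacency matrix of a perfect matching $\tau_b$. The numbers $h_I(\tau_b)$ satisfy the same recursion as the $r_I$, with the same values for $|I|\le1$. Hence $h_I(\tau_b)=r_I$.
\end{proof}

\begin{prop}\label{prop:electroid}
The set $B^n_\tau$ is a basis of $V^n_\tau$.
\end{prop}

\begin{proof}
Let $x$ be the vector of grove partition functions at a point of the cell. By Proposition~\ref{prop:canonical}(2) and continuity, $x^{\otimes n}$ is a nonnegative combination of $B_{n,N}$. A straight cut separating a cyclic interval $I$ meets $h_I(\tau)$ chords, so every resolution $\sigma$ of the chord diagram satisfies $\sigma\le\tau$. Hence $V^n_\tau$ lies in the span of $B^n_\tau$.

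We prove $\dim V_\tau^n\ge|B_\tau^n|$ by induction on $n$ and $\tau$, as in standard monomial theory. For $n=0$ both sides are one. Let $P$ be the noncrossing matching with the same left endpoints as $\tau$. Replacing crossings by nestings shows that $P\le\tau$. So the coordinate $x_P$ does not vanish identically on $\cX_\tau$. Let $\partial$ extract the coefficient of $P$ in the first tensor factor. Since $\partial x^{\otimes n}=x_P\,x^{\otimes(n-1)}$ and $\cX_\tau$ is irreducible, $\partial$ maps $V_\tau^n$ onto $V_\tau^{n-1}$.

Let $b=b_{\bP}\in B_\tau^n$. If $P_1\ne P$, then Lemma~\ref{lem:tau} gives $\tau_b<\tau$ and $P\not\le\tau_b$. By induction $b\in V^n_{\tau_b}\subseteq V^n_\tau$, and $\partial b=0$. So the number of such $b$ is at most the dimension of the kernel of $\partial$ on $V^n_\tau$.

If $P_1=P$, put $\bP'=(P_2,\dots,P_n)$. By Proposition~\ref{prop:canonical}(4) and (5), $\partial b$ lies in $\N B_{n-1,N}$, contains the tuple $\bP'$, and contains no tuple of larger size. So $b_{\bP'}$ is a constituent of $\partial b$, and therefore lies in $B_\tau^{n-1}$. The number of such $b$ is thus at most $|B_\tau^{n-1}|=\dim V_\tau^{n-1}$. Adding the two bounds finishes the proof.
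\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grove}]
In each degree, let $\{E_{\bP}\}$ be the basis dual to $\{b_{\bP}\}$, so that
\[
\Psi_G^{\otimes n}=\sum_{\bP}E_{\bP}(G)\,b_{\bP}.
\]
For $n=1$ we have $\Psi_P=b_P=P$, which gives (1). Part (2) follows from \eqref{eq:psi} and Proposition~\ref{prop:canonical}(2). Multiplication is dual to the inclusion $V_{n'+n'',N}\subseteq V_{n',N}\otimes V_{n'',N}$, so (3) is Proposition~\ref{prop:canonical}(4). Part (4) is Proposition~\ref{prop:promotion}.

The basis statement in (5) is dual to Proposition~\ref{prop:electroid}. The proof of Lemma~\ref{lem:medial} uses only the medial graph, so (2) also holds for cactus networks. A nonzero polynomial with nonnegative coefficients is positive at positive conductances, which gives the rest of (5).
\end{proof}

\section{The case $\Sp(2n,\C)$}\label{sec:sp}

Now let $N=2m$. We determine which $b_{\bP}$ survive under $\Pi$.

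An \emph{oscillating tableau} is a sequence $\varnothing=\lambda^0,\lambda^1,\dots,\lambda^{2m}=\varnothing$ of partitions with at most $n$ rows, in which consecutive terms differ by one box. The number of these is $\dim\Hom_{\Sp(2n)}(W^{\otimes 2m},\C)$, and Sundaram's bijection identifies them with the $(n+1)$-noncrossing matchings of the nodes \cite{Sun,PRW}. Promotion of oscillating tableaux is defined by the rule \eqref{eq:local}. Pfannerer, Rubey, and Westbury \cite{PRW} proved that the bijection takes promotion to rotation.

Call a tuple $\bs$ \emph{paired} if all its blocks have size at most two and each node is a nonsingleton in exactly one layer. For a partition with blocks of size at most two, let $g_k=h_{2k}/2$ be the number of pairs with exactly one node in $[1,k]$. This encodes the partition as a Motzkin path. The vectors $\lambda^k=\mu^{2k}/2$ identify paired fans with oscillating tableaux. If $\bs$ is paired, then $\sort(\bs)$ is the paired fan obtained by sorting the Motzkin heights.

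\begin{lem}\label{lem:survive}
If $\Pi(b_{\bP})\ne0$, then $\bP$ is paired.
\end{lem}

\begin{proof}
Define the degree of a partition of the nodes to be $N$ minus its number of blocks, and add degrees over the layers of a tuple. On nonzero terms, $\theta_{2i}$ raises the degree by one and $\theta_{2i-1}$ lowers it by one. So all tuples in $\Psi_{\bP}$, and hence in $b_{\bP}$, have the degree of $\bP$. By the definition of $\Pi$, some paired tuple occurs in $b_{\bP}$. Therefore $\bP$ has degree $m$.

Next we show that no node $i$ is a singleton in every layer of $\bP$. Let $Y$ be the tangle that inserts an isolated node $i$. It is injective, so the vectors in $Y(B_{n,N-1})$ have at least $|\Fan_{n,N-1}|$ constituents in total. Node $i$ is a singleton throughout each constituent, so their labels lie in $Y(\Fan_{n,N-1})$. By counting, every fan in this set labels such a constituent. None of these constituents contains a paired tuple, which proves the claim.

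At each node, a Dyck path takes one of the pairs of steps up-down, up-up, down-down, or down-up. The first corresponds to a singleton. The last two correspond to a node that is not the smallest in its block. In $\bP$, let $p$ be the total number of up-up pairs, which is also the number of down-down pairs. Let $q$ be the number of down-up pairs. We have shown that $p+q=m$ and $2p+q\ge2m$. So $q=0$, and each node is a nonsingleton exactly once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sp}]
For an $(n+1)$-noncrossing matching $\xi$, let $\bP(\xi)$ be the corresponding paired fan, and put
\[
\cT_\xi=\Pi(b_{\bP(\xi)}).
\]
By Lemmas~\ref{lem:kogan} and~\ref{lem:survive}, these tensors span the space of invariants. Their number is its dimension, so they form a basis.

Let $a_\xi(H)\in\N$ be the coefficient of $b_{\bP(\xi)}$ in $\Psi_H$. Applying $\Pi$ to $\Psi_H$ and to \eqref{eq:psi} gives (1), with $Z[\xi]=E_{\bP(\xi)}(G)$. By Proposition~\ref{prop:canonical}(5), each $b_{\bP}$ is an integer combination of the $\Psi_{\bQ}$. These are vectors of superpositions by Lemma~\ref{lem:triangular}, which gives (2).

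For (3), let $G'$ be $G$ with each node $i$ relabeled $i-1$. Then $\Psi_{G'}=\rho^2\Psi_G$. A cycle of length $2m$ is odd, so
\[
Z_{G'}(v_1,\dots,v_{2m})=-Z_G(v_{2m},v_1,\dots,v_{2m-1}).
\]
Thus $\Pi$ takes the action of $\rho^2$ on $V_{n,2m}$ to the signed rotation in (3). In particular, $\rho^2$ permutes the $b_{\bP}$ with $\bP$ paired. It remains to see that it acts by promotion of oscillating tableaux.

We repeat the proof of Proposition~\ref{prop:promotion} with Motzkin paths. Rotation by one node changes the heights $g_k$ according to \eqref{eq:single}. In the step-by-step construction, the two entries of $(g_k,g'_{k-1})$ differ by one in the layer where node $1$ is paired, and they are equal in all other layers. So again a smaller first entry never has a larger second entry. We obtain a paired tuple $\bs$ that sorts to $\bP$, such that $\rho^2\bs$ sorts to the fan of the promoted tableau. Summing sizes over all paired fans, as before, shows that the two permutations agree.
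\end{proof}

\begin{remark}
Proposition~\ref{prop:canonical}(5) also gives, for every $n$, an explicit basis of the invariants made of coloring tensors, namely the $\Pi(\Psi_{\bP(\xi)})$. It is related to $\{\cT_\xi\}$ by a unitriangular matrix with entries in $\N$. Every $T_H$ has integer coefficients in this explicit basis, but they need not be nonnegative.
\end{remark}

\begin{thebibliography}{BDE+20}

\bibitem[Ari96]{Ari} S. Ariki, \emph{On the decomposition numbers of the Hecke algebra of $G(m,1,n)$}, J. Math. Kyoto Univ. 36 (1996).

\bibitem[BDE+20]{VW} M. Balagovi\'c, Z. Daugherty, I. Entova-Aizenbud, I. Halacheva, J. Hennig, M. S. Im, G. Letzter, E. Norton, V. Serganova, and C. Stroppel, \emph{The affine VW supercategory}, Selecta Math. 26 (2020); arXiv:1801.04178.

\bibitem[BB05]{BB} A. Bj\"orner and F. Brenti, \emph{Combinatorics of Coxeter groups}, Springer, 2005.

\bibitem[BSW20]{BSW} J. Brundan, A. Savage, and B. Webster, \emph{Heisenberg and Kac--Moody categorification}, Selecta Math. 26 (2020).

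\bibitem[CE21]{CE} K. Coulembier and M. Ehrig, \emph{The periplectic Brauer algebra III: The Deligne category}, Algebr. Represent. Theory 24 (2021); arXiv:1704.07547.

\bibitem[CIM98]{CIM} E. B. Curtis, D. Ingerman, and J. A. Morrow, \emph{Circular planar graphs and resistor networks}, Linear Algebra Appl. 283 (1998).

\bibitem[GLX25]{GLX} Y. Gao, T. Lam, and Z. Xu, \emph{Electrical networks and the grove algebra}, Canad. J. Math. 77 (2025); arXiv:2208.12798.

\bibitem[HKP26]{HKP} S. Hopkins, J. Kim, and S. Pfannerer, \emph{Cyclic sieving for staircase plane partitions via crystals and electrical networks}, arXiv:2607.14028.

\bibitem[KW11]{KW} R. Kenyon and D. Wilson, \emph{Boundary partitions in trees and dimers}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[Kle05]{Kle} A. Kleshchev, \emph{Linear and projective representations of symmetric groups}, Cambridge University Press, 2005.

\bibitem[Kog26]{Kog} D. Kogan, \emph{Electrical networks and symplectic invariants}, arXiv:2610.07539.

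\bibitem[Lam18]{Lam} T. Lam, \emph{Electroid varieties and a compactification of the space of electrical networks}, Adv. Math. 338 (2018); arXiv:1402.6261.

\bibitem[Lam19]{Lam2} T. Lam, \emph{Cyclic Demazure modules and positroid varieties}, Electron. J. Combin. 26 (2019).

\bibitem[LP15]{LP} T. Lam and P. Pylyavskyy, \emph{Electrical networks and Lie theory}, Algebra Number Theory 9 (2015).

\bibitem[LT00]{LT} B. Leclerc and P. Toffin, \emph{A simple algorithm for computing the global crystal basis of an irreducible $U_q(\mathfrak{sl}_n)$-module}, Internat. J. Algebra Comput. 10 (2000).

\bibitem[NS25]{NS} J. Nehme and C. Stroppel, \emph{The quantum $\epsilon$lectrical Hopf algebra and categorification of Fock space}, arXiv:2504.17952.

\bibitem[PRW20]{PRW} S. Pfannerer, M. Rubey, and B. Westbury, \emph{Promotion on oscillating and alternating tableaux and rotation of matchings and permutations}, Algebr. Comb. 3 (2020).

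\bibitem[Rho10]{Rho} B. Rhoades, \emph{Cyclic sieving, promotion, and representation theory}, J. Combin. Theory Ser. A 117 (2010).

\bibitem[Sun86]{Sun} S. Sundaram, \emph{On the combinatorics of representations of $\Sp(2n,\C)$}, Ph.D. thesis, MIT, 1986.

\end{thebibliography}

\end{document}
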